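\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{microtype}
\usepackage{cite}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\bp}{\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Ch}{\mathcal T}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
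\allowdisplaybreaks[2]
\title[A sphere theorem for Hermitian manifolds]{A sphere theorem for Hermitian manifolds with pinched real bisectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The classical pinching theorems for complex projective space assume that the metric is K\"ahler. We prove one for arbitrary Hermitian metrics. Normalize the real bisectional curvature of Yang--Zheng so that it is constant on complex space forms. If it is positive and pointwise $\delta$-pinched on a compact Hermitian $n$-fold, with $\delta>1-\frac1{4(n-1)}$, then the manifold is biholomorphic to $\CP^n$. No bound on the torsion is required, and the manifold is not assumed to admit a K\"ahler metric. The main step is the construction of a rational curve on every compact complex manifold tamed by a symplectic form in its first Chern class. We also show that the optimal pinching constant of the unnormalized real bisectional curvature is $2/(n+1)$ for both signs, and that only complex space forms attain it.
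\end{abstract}
\maketitle

\section{Introduction}

In K\"ahler geometry, projective space is characterized by the curvature in a stable way. A compact K\"ahler manifold with constant positive holomorphic sectional curvature is $\CP^n$ with the Fubini--Study metric. If the curvature is only strictly $1/2$-pinched, then the bisectional curvature is positive \cite{BiG}, and the manifold is still biholomorphic to $\CP^n$ by Mori \cite{Mori} and Siu--Yau \cite{SY}.

Let $(M^n,h)$ be a Hermitian manifold, and let $R$ be the curvature of its Chern connection. Its holomorphic sectional curvature is
\[
 H_h(v)=\frac{R(v,\bar v,v,\bar v)}{|v|_h^4}.
\]
The Hermitian version of the first statement above was a conjecture for several decades. For compact surfaces it is due to Balas--Gauduchon \cite{BG} and Apostolov--Davidov--Mu\v skarov \cite{ADM}. Qin--Tian treated threefolds \cite{QT1} and negative constants \cite{QT2}. Wang--Zheng \cite{WZ} then proved in all dimensions that a compact Hermitian manifold with $H_h\equiv c\ne0$ is K\"ahler. For $c=0$ the metric is Chern flat when $n\le3$ \cite{BG,CZ}, and there are counterexamples when $n\ge7$ \cite{QT1}.

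These are rigidity theorems for an equation. The proof in \cite{WZ} uses real analyticity and exact differential consequences of $H_h\equiv c$, so it gives no information about metrics whose curvature is only close to a constant. The purpose of this paper is to prove a pinching theorem in the Hermitian setting.

We work with the real bisectional curvature of Yang--Zheng \cite{YZ}. For a unitary frame $e$ and $a\in\mathbb R^n_{\ge0}\setminus\{0\}$, put
\begin{equation}\label{eq:Bdef}
 B_h(e,a)=\frac{\sum_{i,j}R_{i\bar ij\bar j}a_ia_j}{\sum_ia_i^2},
 \qquad
 \widehat B_h(e,a)=\frac{2\sum_{i,j}R_{i\bar ij\bar j}a_ia_j}{(\sum_ia_i)^2+\sum_ia_i^2}.
\end{equation}
The first quantity is the one introduced in \cite{YZ}. We call the second the \emph{normalized} real bisectional curvature. They have the same sign, and both equal $H_h(e_1)$ when $a=(1,0,\ldots,0)$. On a complex space form of curvature $c$ one has $\widehat B_h\equiv c$, whereas $B_h$ takes all values between $c$ and $(n+1)c/2$.

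After partial results in \cite{YZ,ZZ}, Tang settled the case of constant $B_h$.

\begin{proposition}[Tang \cite{Tang}]\label{prop:Tang}
If $B_h\equiv c$ on a compact Hermitian manifold of dimension $n\ge2$, then $c=0$ and $h$ is Chern flat.
\end{proposition}

We say that $\widehat B_h$ is \emph{pointwise $\delta$-pinched} if there is a continuous function $K>0$ such that
\[
 \delta K(x)\le\widehat B_h(e,a)\le K(x)
\]
for every $x\in M$, every unitary frame $e$ at $x$, and every $a$. Our main result is the following.

\begin{theorem}\label{thm:sphere}
Let $(M^n,h)$ be a compact Hermitian manifold with $n\ge2$. If $\widehat B_h$ is pointwise $\delta$-pinched and
\[
 \delta>1-\frac1{4(n-1)},
\]
then $M$ is biholomorphic to $\CP^n$.
\end{theorem}

The hypothesis involves only the tensor $R_{i\bar jk\bar\ell}+R_{k\bar\ell i\bar j}$. At a given point it places no bound on the torsion, the bisectional curvature, or the first Chern--Ricci form. Thus Mori's theorem cannot be applied to the metric $h$, and one does not know in advance that $M$ is K\"ahler.

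We deduce Theorem~\ref{thm:sphere} from a criterion involving the third Chern--Ricci tensor.

\begin{theorem}\label{thm:Ric3}
Let $(M^n,h)$ be a compact Hermitian manifold with $n\ge2$ and $\Rea\Ric^{(3)}_h>0$. Then $M$ contains a rational curve. If in addition
\begin{equation}\label{eq:criterion}
 \Rea\Ric_h^{(3)}(v,\bar v)>\frac n2H_h(v)
\end{equation}
for every unit vector $v$, then $M$ is biholomorphic to $\CP^n$.
\end{theorem}

The constant $n/2$ is sharp: the symmetric metric on the quadric satisfies \eqref{eq:criterion} with $\ge$ in place of $>$.

The starting point is an observation from \cite{Tang}. The form $\Rea\Ric_h^{(3)}$ differs from the first Chern--Ricci form by the $(1,1)$-part of an exact form. Tang used this to show that a metric of nonzero constant real bisectional curvature is pluriclosed. We use it to produce a symplectic form in the class $2\pi c_1(M)$ which tames the complex structure. Theorem~\ref{thm:Ric3} then reduces to a statement in which no curvature appears.

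\begin{theorem}\label{thm:Mori}
Let $M^n$ be a compact complex manifold with $n\ge2$. Suppose that the de Rham class $2\pi c_1(M)$ contains a closed real two-form whose $(1,1)$-part is positive definite. Then $M$ contains a rational curve. If every rational curve in $M$ has anticanonical degree at least $n+1$, then $M$ is biholomorphic to $\CP^n$.
\end{theorem}

For projective manifolds these are theorems of Mori \cite{Mori} and Cho--Miyaoka--Shepherd-Barron \cite{CMSB}. In our situation there is no reduction to positive characteristic. Instead we use the method of maximizing holomorphic discs, which was introduced in \cite{OpenAI} and extended to non-K\"ahler manifolds by Qin--Tian \cite{QT2} in order to prove that compact hyperbolic manifolds have ample canonical bundle. Here $M$ is not hyperbolic, and the derivatives of discs are unbounded. We maximize
\[
 \log\bigl(1+|f'(0)|^2\bigr)-\eps\,\Ch_\rho(f)-\eps A(f),
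\]
where $A$ is the area and $\Ch_\rho$ is the Nevanlinna characteristic of the anticanonical bundle. The second variation shows that the characteristic of a maximizer is $O(\log|f'(0)|)$, while $|f'(0)|\to\infty$ as $\eps\to0$. This forces a rational curve to appear. A rigidity argument for curves of minimal degree then shows that $M$ is projective, at which point \cite{CMSB} applies.

A pinching constant independent of the dimension gives the following.

\begin{corollary}\label{cor:34}
Let $(M^n,h)$ be compact, with $n\ge2$ and $\widehat B_h$ pointwise $\delta$-pinched for some $\delta\ge3/4$. Then $M$ contains a rational curve, and every rational curve has anticanonical degree at least $2+(n-1)(4\delta-3)$. If $M$ is in the Fujiki class $\mathcal C$, then $M$ is Fano.
\end{corollary}

Our last result concerns the unnormalized curvature. For $c\ne0$, Proposition~\ref{prop:Tang} says that the pinching constant of $B_h$ cannot be $1$. We find the largest possible constant and the metrics which attain it.

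\begin{theorem}\label{thm:optimal}
Let $(M^n,h)$ be a compact Hermitian manifold with $n\ge2$, and let $\delta>0$. Assume one of the following:
\begin{enumerate}
 \item $\delta K\le B_h\le K$ for a continuous function $K>0$;
 \item $-K\le B_h\le-\delta K$ for a constant $K>0$.
\end{enumerate}
Then $\delta\le2/(n+1)$. Equality is possible if and only if $h$ is a K\"ahler metric of constant holomorphic sectional curvature.
\end{theorem}

Section~\ref{sec:prelim} contains the curvature identities and the known results that we quote. In Section~\ref{sec:discs} we construct the rational curve. Theorems~\ref{thm:sphere}, \ref{thm:Ric3} and \ref{thm:Mori} and Corollary~\ref{cor:34} are proved in Section~\ref{sec:sphere}, and Theorem~\ref{thm:optimal} in Section~\ref{sec:optimal}. Remark~\ref{rem:scope} lists what is left open.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Chern connection and its Ricci tensors}
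All manifolds are connected. We follow the conventions of \cite{Tang}. Thus $\omega=\ii h_{i\bar j}dz^i\wedge d\bar z^j$ and
\[
 T^k_{ij}=h^{k\bar\ell}(\partial_ih_{j\bar\ell}-\partial_jh_{i\bar\ell}),\qquad
 R_{i\bar jk\bar\ell}=-\partial_i\partial_{\bar j}h_{k\bar\ell}
 +h^{p\bar q}\partial_ih_{k\bar q}\,\partial_{\bar j}h_{p\bar\ell}.
\]
The torsion one-form $\eta$ has components $\eta_i=\sum_rT^r_{ri}$, and it vanishes exactly when $d\omega^{n-1}=0$. In a unitary frame,
\begin{align*}
 \Ric^{(1)}_{i\bar j}&=\sum_rR_{i\bar jr\bar r},&
 \Ric^{(2)}_{i\bar j}&=\sum_rR_{r\bar ri\bar j},\\
 \Ric^{(3)}_{i\bar j}&=\sum_rR_{i\bar rr\bar j},&
 \Ric^{(4)}_{i\bar j}&=\sum_rR_{r\bar ji\bar r}.
\end{align*}
We identify these tensors with $(1,1)$-forms in the same way as $h$ with $\omega$. The last two forms are conjugate, so $\Rea\Ric^{(3)}=\frac12(\Ric^{(3)}+\Ric^{(4)})$. The form $\Ric^{(1)}=-\ii\partial\bp\log\det h$ represents $2\pi c_1(M)$. Put $s=\tr_h\Ric^{(1)}$ and $\hat s=\tr_h\Ric^{(3)}$.

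The trace of the Bianchi identity $T^\ell_{ik,\bar j}=R_{k\bar ji\bar\ell}-R_{i\bar jk\bar\ell}$ gives
\begin{equation}\label{eq:Riceta}
 \Ric^{(4)}=\Ric^{(1)}+\ii\bp\eta,\qquad
 \Ric^{(3)}=\Ric^{(1)}-\ii\partial\bar\eta.
\end{equation}
On a compact manifold, integration by parts yields Gauduchon's formula \cite{Gauduchon}
\begin{equation}\label{eq:Gauduchon}
 \int_M(s-\hat s)\,\omega^n=\int_M|\eta|^2\,\omega^n.
\end{equation}
We shall also use Berger's averaging formula: $s+\hat s$ is $n(n+1)$ times the mean of $H_h$ over the unit sphere.

\subsection{A taming form and the degree of rational curves}
A \emph{rational curve} is a nonconstant holomorphic map $f:\CP^1\to M$. Its \emph{degree} is $\deg f=\deg f^*K_M^{-1}$.

\begin{lemma}\label{lem:tame}
The real two-form
\[
 \Omega=\Ric_h^{(1)}+\frac{\ii}2\,d(\eta-\bar\eta)
\]
is closed, represents $2\pi c_1(M)$, and has $(1,1)$-part $\Rea\Ric_h^{(3)}$. If $\gamma>0$ and $\Rea\Ric_h^{(3)}(v,\bar v)\ge\gamma H_h(v)$ for all unit vectors $v$, then every rational curve has degree at least $2\gamma$. A strict inequality in the hypothesis gives a strict inequality in the conclusion.
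\end{lemma}
\begin{proof}
The first assertion follows from \eqref{eq:Riceta}. Let $f$ be a rational curve, and let $L\subset f^*T^{1,0}M$ be the saturation of the image of $df$. Then $\deg L\ge2$. Curvature decreases in holomorphic subbundles, so the curvature form of $L$ is at most $H_h(f')f^*\omega$. Therefore
\[
 2\pi\deg f=\int_{\CP^1}f^*\Rea\Ric_h^{(3)}
 \ge\gamma\int_{\CP^1}H_h(f')\,f^*\omega\ge4\pi\gamma.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:pinch}
Suppose that $\delta K\le\widehat B_h\le K$ at a point, with $K>0$ and $\delta\ge3/4$. Then, for every unit vector $v$ at that point,
\[
 \Rea\Ric_h^{(3)}(v,\bar v)\ge\Bigl(1+\frac{(n-1)(4\delta-3)}2\Bigr)H_h(v)>0.
\]
\end{lemma}
\begin{proof}
Extend $v=e_1$ to a unitary frame and fix $r\ge2$. For $w=e_1+e^{\ii\theta}e_r$ we have $R(w,\bar w,w,\bar w)\ge4\delta K$. Averaging over $\theta$ gives
\[
 \bigl(R_{1\bar11\bar1}+R_{r\bar rr\bar r}+R_{1\bar1r\bar r}+R_{r\bar r1\bar1}\bigr)
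 +2\Rea R_{1\bar rr\bar1}\ge4\delta K.
\]
The expression in parentheses is $3\widehat B_h(e,a)$, where $a_1=a_r=1$ and the other entries are zero. It is therefore at most $3K$, and $2\Rea R_{1\bar rr\bar1}\ge(4\delta-3)K$. Sum over $r$ and use $0<H_h(v)\le K$.
\end{proof}

\subsection{Results from the literature}
We use the following theorems.
\begin{enumerate}
\item[(F1)] A compact complex manifold without nonconstant entire curves has ample canonical bundle (Qin--Tian \cite{QT2}; the K\"ahler case is in \cite{OpenAI}).
\item[(F2)] A compact complex manifold is Moishezon if the irreducible components of its space of one-cycles are compact and any two of its points lie on a connected compact curve (Campana \cite[Theorem 4.5]{Campana}).
\item[(F3)] A manifold in the Fujiki class $\mathcal C$ which carries a pluriclosed metric is K\"ahler (Chiose \cite{Chiose}).
\item[(F4)] A uniruled projective manifold of dimension $n$ on which every rational curve has degree at least $n+1$ is $\CP^n$ (Cho--Miyaoka--Shepherd-Barron \cite{CMSB}).
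\item[(F5)] A Hermitian holomorphic vector bundle defined near the closed unit disc has a holomorphic frame on the disc which is smooth up to the boundary and unitary along the boundary (Wiener--Masani \cite{WM}; see \cite{Donaldson} for smoothness).
\end{enumerate}
We also use Brody's reparametrization lemma \cite{Brody}, and removal of singularities and Gromov compactness for tame complex structures \cite[Chapters 4 and 5]{MS}.

\section{Existence of a rational curve}\label{sec:discs}

In this section we prove the first assertion of Theorem~\ref{thm:Mori}. Let $\Omega$ be the given closed form and let $\alpha=\Omega^{1,1}$. Since $d\Omega=0$, we have $\partial\bp\alpha=0$. Throughout the section, norms, $\nabla$, $T$, $\eta$ and $R$ refer to the Hermitian metric $\alpha$, and $\rho$ is its first Chern--Ricci form. There is a real one-form $\lambda$ with
\begin{equation}\label{eq:lambda}
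 \Omega=\rho+d\lambda.
\end{equation}
We argue by contradiction and \emph{assume that $M$ contains no rational curve}.

\subsection{Area and characteristic of a disc}
Let $\D$ be the unit disc. Let $d\mu$ be Lebesgue measure divided by $\pi$, and let $\av$ denote the mean over $\partial\D$. For $u\in C^2(\overline\D)$,
\begin{equation}\label{eq:Green}
 \av u-u(0)=\int_\D\log\frac1{|\zeta|^2}\,u_{\zeta\bar\zeta}\,d\mu,
 \qquad \int_\D u_{\bar\zeta}\,d\mu=\av(\zeta u).
\end{equation}
For a real form $\theta=\ii\theta_{i\bar j}dz^i\wedge d\bar z^j$, write $\theta[v]=\theta_{i\bar j}v^i\bar v^j$. For a holomorphic map $f:\D\to M$, set
\[
 A(f)=\int_\D|f'|^2\,d\mu,\qquad
 \Ch_\theta(f)=\int_\D\log\frac1{|\zeta|^2}\,\theta[f']\,d\mu.
\]
If $f_r(\zeta)=f(r\zeta)$, then
\begin{equation}\label{eq:TA}
 \Ch_\alpha(f)=\int_0^1A(f_r)\,\frac{2\,dr}r.
\end{equation}

\begin{lemma}\label{lem:compact}
For each $a>0$ there is a constant $C(a)$ such that every disc with $A(f)\le a$ satisfies
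\[
 (1-|\zeta|^2)|f'(\zeta)|\le C(a),\qquad \Ch_\alpha(f)\le C(a).
\]
For each $k>0$ there is a constant $C_k$ such that every disc satisfies
\begin{equation}\label{eq:logbound}
 k\log\bigl(1+|f'(0)|^2\bigr)\le\Ch_\alpha(f)+C_k.
\end{equation}
\end{lemma}
\begin{proof}
If the first bound failed, Brody's lemma would give a nonconstant entire curve of finite area. By removal of singularities it would extend to a rational curve. The second bound follows from the first on $|\zeta|\le1/2$, and from the area bound elsewhere.

For \eqref{eq:logbound}, let $m=|f'(0)|$ and $r=m^{-1/2}$. If $m$ is large in terms of $k$, then $|f_r'(0)|=\sqrt m>C(4k)$, so $A(f_r)>4k$. By \eqref{eq:TA}, $\Ch_\alpha(f)\ge4k\log m\ge k\log(1+m^2)$.
\end{proof}

The form $\rho$ need not be positive. The next lemma is the substitute for positivity.

\begin{lemma}\label{lem:compare}
There is a constant $C$ such that every disc of finite area satisfies
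\begin{equation}\label{eq:compare}
 \Ch_\rho(f)\ge\frac12\Ch_\alpha(f)-C\log\bigl(2+A(f)\bigr).
\end{equation}
\end{lemma}
\begin{proof}
Write $\Ch=\Ch_\alpha(f)$ and $A=A(f)$. By \eqref{eq:lambda}, $f^*(\alpha-\rho)=d(f^*\lambda)$. Stokes' theorem, applied to $f_r$ with $r\to1$, gives
\[
 |\Ch-\Ch_\rho(f)|\le C_0\int_\D\frac{|f'|}{|\zeta|}\,d\mu,
\]
where $C_0$ depends only on $\lambda$.

We first treat $|\zeta|<1/2$. For $j\ge1$ put $r_j=2^{-j}$ and $A_j=A(f_{r_j})$. By \eqref{eq:TA}, $\sum_jA_j\le\Ch$. By Cauchy--Schwarz, the annulus $r_{j+1}<|\zeta|<r_j$ contributes at most $2\sqrt{A_j}$ to the integral. Fix $a>0$, and let $j_0$ be the first index with $A_{j_0}\le a$. The annuli with $j<j_0$ contribute at most $2\Ch/\sqrt a$, and the annulus $j=j_0$ contributes at most $2\sqrt a$. On $|\zeta|<r_{j_0}/2$, Lemma~\ref{lem:compact} gives $|f'|\le2C(a)/r_{j_0}$, so this disc contributes at most $2C(a)$.

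For the remaining region put $t=1/(2+A)$. Since $\log|\zeta|^{-2}\ge1-|\zeta|$, Cauchy--Schwarz bounds the contribution of $1/2<|\zeta|<1-t$ by $C\sqrt{\Ch\log(1/t)}$. It bounds the contribution of $|\zeta|>1-t$ by $C\sqrt{At}\le C$. Choose $a$ with $2C_0/\sqrt a\le1/4$. Young's inequality now gives \eqref{eq:compare}.
\end{proof}

\subsection{Maximizing discs}
The bundle $K_M$ is not ample. Otherwise $M$ would contain a compact curve $Y$ with $\int_Y\rho<0$, whereas $\int_Y\rho=\int_Y\alpha>0$ by \eqref{eq:lambda}. By (F1) and Brody's lemma there is an entire curve $\phi:\C\to M$ with $|\phi'|\le|\phi'(0)|=1$. Put $x_0=\phi(0)$.

For $0<\eps<1$ we consider, on discs of finite area with $f(0)=x_0$, the functional
\[
 \Phi(f)=\log\bigl(1+|f'(0)|^2\bigr)-\eps\,\Ch_\rho(f)-\eps A(f).
\]

\begin{lemma}\label{lem:max}
The functional $\Phi$ attains its supremum. If $f$ is a maximizer and $m=|f'(0)|$, then
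\begin{equation}\label{eq:maxbound}
 \log\frac1\eps+\frac\eps2A(f)\le\log(1+m^2)+C,
\end{equation}
where $C$ is independent of $\eps$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:compare},
\begin{equation}\label{eq:Phiupper}
 \Phi(f)\le\log\bigl(1+|f'(0)|^2\bigr)-\frac\eps2\Ch_\alpha(f)-\frac\eps2A(f)+C.
\end{equation}
Together with \eqref{eq:logbound} for $k=2/\eps$, this shows that $\Phi$ is bounded above and that a maximizing sequence has bounded area. By Lemma~\ref{lem:compact}, a subsequence converges locally uniformly. The area is lower semicontinuous. The characteristic $\Ch_\rho$ converges, because its weight tends to zero at $\partial\D$ and the areas are bounded. Hence the limit is a maximizer.

The disc $\zeta\mapsto\phi(\zeta/\sqrt\eps)$ shows that $\sup\Phi\ge\log(1/\eps)-C$. Now \eqref{eq:maxbound} follows from \eqref{eq:Phiupper}.
\end{proof}

\subsection{The second variation}
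The key estimate is the following.

\begin{proposition}\label{prop:variation}
There is a constant $C$, independent of $\eps$, such that every maximizer $f$ satisfies
\begin{equation}\label{eq:variation}
 \exp\Bigl(\frac1n\Ch_\rho(f)\Bigr)\le C\eps\bigl(1+A(f)\bigr)(1+m^2)^2,
 \qquad m=|f'(0)|.
\end{equation}
\end{proposition}

We have no regularity of $f$ at the boundary. We therefore deform $g=f_r$, where $r=1-\sigma$ and $\sigma$ is small. Passing from $f$ to $g$ costs $O(\sigma)$, while the constants in the deformation grow only like powers of
\[
 L=\log(1/\sigma).
\]
In this subsection, $C_f$ and $c_f$ denote positive constants which may depend on $f$ and $\eps$, but not on $\sigma$. We have $|g'|\le C_f/\sigma$ by Lemma~\ref{lem:compact}. Moreover, $A(g)\le A(f)$ and $|\Ch_\rho(g)-\Ch_\rho(f)|\le C_f\sigma$. Hence
\begin{equation}\label{eq:shrink}
 \Phi(g)\ge\Phi(f)-C_f\sigma.
\end{equation}

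By (F5), choose a holomorphic frame $s_1,\ldots,s_n$ of $g^*T^{1,0}M$ which is unitary on $\partial\D$. Let $G=(\inner{s_j}{s_k})$.

\begin{lemma}\label{lem:frame}
We have
\begin{equation}\label{eq:frameexact}
 \log\det G(0)=\Ch_\rho(g),\qquad
 \int_\D(\tr G)_{\zeta\bar\zeta}\,d\mu=-\int_\D\rho[g']\,d\mu.
\end{equation}
Furthermore, $C_f^{-1}I\le G\le C_fI$ and $\|\nabla_\zeta s_j\|_{L^2(\D)}\le C_f$.
\end{lemma}
\begin{proof}
The function $\log\det G$ vanishes on $\partial\D$ and satisfies $(\log\det G)_{\zeta\bar\zeta}=-\rho[g']$. This gives the first identity. Since $G=I$ on $\partial\D$, the first derivatives of $\tr G$ and $\log\det G$ agree there. This gives the second.

Let $s=\sum c_js_j$ with a constant unit vector $c$. Then $(\log|s|^2)_{\zeta\bar\zeta}\ge-C|g'|^2$, and $\log|s|^2=0$ on $\partial\D$. For any automorphism $\psi$ of $\D$, formula \eqref{eq:Green} yields
\[
 \log|s(\psi(0))|^2\le C\,\Ch_\alpha(g\circ\psi).
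\]
The right-hand side is at most $C_f$ by Lemma~\ref{lem:compact}, since $A(g\circ\psi)\le A(f)$. The same argument applies to the dual frame, so $G$ and $G^{-1}$ are bounded. Finally, integrate
\[
 (\tr G)_{\zeta\bar\zeta}=\sum_j\bigl(|\nabla_\zeta s_j|^2-R(g',\overline{g'},s_j,\bar s_j)\bigr)
\]
and use \eqref{eq:frameexact} to obtain the $L^2$ bound.
\end{proof}

\begin{lemma}\label{lem:family}
Fix $j$. There is a holomorphic map $F(\zeta,\tau)$, defined for $\zeta\in\D$ and $|\tau|<\tau_0=c_f/L$ and smooth up to $|\zeta|=1$, such that
\[
 F(\zeta,0)=g(\zeta),\qquad F(0,\tau)=x_0,\qquad F_\tau(\zeta,0)=\zeta s_j(\zeta).
\]
The function $\varphi_j(\tau)=\Phi(F(\cdot,\tau))$ has third derivatives bounded by $C_fL^3$ on $|\tau|\le\tau_0/2$.
\end{lemma}
\begin{proof}
Choose a finite holomorphic atlas $\{z_a\}$ and a subordinate partition of unity $\{\chi_a\}$. For $y$ near $x$, the vector
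\[
 \sum_a\chi_a(x)\,\bigl(dz_a(x)\bigr)^{-1}\bigl(z_a(y)-z_a(x)\bigr)\in T_x^{1,0}M
\]
is holomorphic in $y$, with derivative the identity at $y=x$. Inverting it, we obtain a smooth map $E(x,v)\in M$, defined for small $v\in T_x^{1,0}M$ and holomorphic in $v$. In holomorphic coordinates $E(x,v)=x+v+O(|v|^2)$, and hence $\partial_{\bar x}E=O(|v|^2)$.

For a small section $\xi$ of $g^*T^{1,0}M$, the map $E(g,\xi)$ is holomorphic precisely when
\[
 \xi_{\bar\zeta}=-(\partial_vE)^{-1}(\partial_{\bar x}E)\,\overline{g'}.
\]
The right-hand side does not depend on the choice of holomorphic coordinates. Write $\xi=\sum w_ks_k$. By Lemma~\ref{lem:frame}, the equation becomes $w_{\bar\zeta}=N(\zeta,w)$, where $N$ is holomorphic in $w$ for $|w|\le c_f$ and
\[
 |N|\le C_f|g'||w|^2,\qquad |\partial_wN|\le C_f|g'||w|.
\]

Let $Pu(\zeta)=\int_\D u(z)(\zeta-z)^{-1}d\mu(z)$ be the Cauchy transform, and put $P_0u=Pu-Pu(0)$. For every $\zeta\in\overline\D$,
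\[
 \int_\D\frac{|g'(z)|}{|\zeta-z|}\,d\mu(z)\le C_fL.
\]
To see this, use $|g'|\le C_f/\sigma$ where $|z-\zeta|<\sigma$, and Cauchy--Schwarz elsewhere. Let $\mathbf e_j$ be the $j$th basis vector of $\C^n$. If $|\tau|<\tau_0=c_f/L$ with $c_f$ small, the contraction principle in $C^0(\overline\D)$ solves
\[
 w=\tau\zeta\,\mathbf e_j+P_0N(\cdot,w).
\]
The solution is holomorphic in $\tau$, vanishes at $\zeta=0$, and satisfies $\|w\|_\infty\le2|\tau|$. In particular, $w=\tau\zeta\mathbf e_j+O(\tau^2)$. The Sobolev and H\"older estimates for $P$ show that $w$ is smooth on $\overline\D$. Thus $F=E(g,\xi)$ has the first three properties.

The operator $\partial_\zeta P$ is bounded on $L^2$, so $\|w_\zeta\|_{L^2}\le C_f$. With Lemma~\ref{lem:frame}, this gives
\[
 \|\xi\|_\infty+\|\nabla_\zeta\xi\|_{L^2}\le C_f\qquad(|\tau|<\tau_0).
\]
Both $\xi$ and $\nabla_\zeta\xi$ are holomorphic in $\tau$. By Cauchy's estimates, their $k$th derivatives in $\tau$ are bounded by $C_fL^k$ in the same norms, for $k\le3$ and $|\tau|\le\tau_0/2$. Now $|F_\zeta|^2$ and $\rho[F_\zeta]$ are Hermitian quadratic expressions in $(g',\nabla_\zeta\xi)$, whose coefficients are fixed smooth functions of $(g,\xi)$. Hence the third derivatives in $\tau,\bar\tau$ of these two functions have $L^1$ norm at most $C_fL^3$.

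This proves the required bound for $A(F)$, and for the part of $\Ch_\rho(F)$ over $|\zeta|\ge1/2$. On $|\zeta|\le3/4$, the map $g$ has derivative at most $C_f$, and $F$ stays within distance $C_f\tau_0$ of $g$. Cauchy's estimates in holomorphic charts therefore give pointwise bounds $C_fL^k$ for the $k$th derivatives of $F$ and $F_\zeta$ in $\tau$, on $|\zeta|\le1/2$. These control the rest of $\Ch_\rho(F)$ and the term $\log(1+|F_\zeta(0,\tau)|^2)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:variation}]
Since $f$ is a maximizer, $\varphi_j\le\Phi(f)$. Average $\varphi_j$ over the circle $|\tau|=t$. By Taylor's formula, \eqref{eq:shrink} and Lemma~\ref{lem:family},
\[
 t^2(\varphi_j)_{\tau\bar\tau}(0)\le C_f\sigma+C_fL^3t^3.
\]
We may take $t=\sigma^{1/3}$, which is less than $\tau_0/2$ for small $\sigma$. Therefore
\begin{equation}\label{eq:levi}
 \limsup_{\sigma\to0}\sum_j(\varphi_j)_{\tau\bar\tau}(0)\le0.
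\end{equation}
We compute the contribution of each term of $\Phi$ to this sum.

The vector $F_\zeta(0,\tau)$ lies in the fixed space $T_{x_0}^{1,0}M$. It is holomorphic in $\tau$, with derivative $s_j(0)$ at $\tau=0$. By the arithmetic--geometric mean inequality and \eqref{eq:frameexact}, the logarithmic term contributes at least
\begin{equation}\label{eq:term1}
 \frac{\tr G(0)}{(1+m^2)^2}\ge\frac{n\exp(\Ch_\rho(g)/n)}{(1+m^2)^2}.
\end{equation}

Since $\rho$ is a closed $(1,1)$-form, $(\rho[F_\zeta])_{\tau\bar\tau}=(\rho[F_\tau])_{\zeta\bar\zeta}$. By \eqref{eq:Green},
\begin{equation}\label{eq:term2}
 \sum_j\Ch_\rho(F)_{\tau\bar\tau}\big|_{\tau=0}
 =\sum_j\av\rho[\zeta s_j]=\av\bigl((\tr_\alpha\rho)\circ g\bigr)\le C.
\end{equation}

For the area, let $b_{\zeta\bar\zeta},b_{\zeta\bar\tau},b_{\tau\bar\zeta},b_{\tau\bar\tau}$ be the coefficients of $F^*\alpha$. The equation $\partial\bp\alpha=0$ and the definition of torsion give
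\begin{align*}
 \partial_\tau\partial_{\bar\tau}b_{\zeta\bar\zeta}
 &=-\partial_\zeta\partial_{\bar\zeta}b_{\tau\bar\tau}
 +2\Rea\,\partial_{\bar\zeta}\partial_\tau b_{\zeta\bar\tau},\\
 \partial_\tau b_{\zeta\bar\tau}
 &=\partial_\zeta b_{\tau\bar\tau}+\inner{T(F_\tau,F_\zeta)}{F_\tau}.
\end{align*}
Thus
\[
 (|F_\zeta|^2)_{\tau\bar\tau}=(|F_\tau|^2)_{\zeta\bar\zeta}
 +2\Rea\,\partial_{\bar\zeta}\inner{T(F_\tau,F_\zeta)}{F_\tau}.
\]
Set $\tau=0$, sum over $j$, and integrate. Both terms on the right reduce to the boundary, where the frame $\zeta s_j$ is unitary. Using \eqref{eq:Green} and \eqref{eq:frameexact}, we obtain
\begin{align}
 \sum_jA(F)_{\tau\bar\tau}\big|_{\tau=0}
 &=n-\int_\D\rho[g']\,d\mu+2\Rea\av\bigl(\zeta\,\eta(g')\bigr)\notag\\
 &=n-\int_\D\rho[g']\,d\mu+2\Rea\int_\D\partial_{\bar\zeta}\bigl(\eta(g')\bigr)\,d\mu
 \le n+CA(f).\label{eq:term3}
\end{align}
The constants in \eqref{eq:term2} and \eqref{eq:term3} depend only on $(M,\alpha)$. Substitute \eqref{eq:term1}--\eqref{eq:term3} into \eqref{eq:levi} and let $\sigma\to0$. This gives \eqref{eq:variation}.
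\end{proof}

\begin{proposition}\label{prop:rational}
Under the hypothesis of Theorem~\ref{thm:Mori}, $M$ contains a rational curve.
\end{proposition}
\begin{proof}
Suppose not. For each $\eps$ let $f$ be a maximizer, and put $m=|f'(0)|$. By \eqref{eq:maxbound},
\[
 \eps^{-1}\le C(1+m^2),\qquad \eps A(f)\le2\log(1+m^2)+C.
\]
Hence $m\to\infty$ as $\eps\to0$, and $A(f)\le C(1+m^2)^2$. Lemma~\ref{lem:compare} and Proposition~\ref{prop:variation} now give
\[
 \Ch_\alpha(f)\le2\Ch_\rho(f)+C\log\bigl(2+A(f)\bigr)\le C_1\log(1+m^2)+C_1,
\]
with $C_1$ independent of $\eps$. For small $\eps$ this contradicts \eqref{eq:logbound} with $k=C_1+1$.
\end{proof}

\section{The sphere theorem}\label{sec:sphere}

\subsection{Curves of minimal degree}
We keep the hypothesis of Theorem~\ref{thm:Mori}. The $\alpha$-area of a rational curve is $2\pi$ times its degree, so all degrees are positive. Let $d$ be the least degree, and let $x$ be a point on a rational curve of degree $d$. Let $\mathcal H$ be the complex space of holomorphic maps $f:\CP^1\to M$ of degree $d$ with $f(0)=x$. The deformation theory of maps \cite{Horikawa}, \cite[Section II.1]{Kollar} shows that each irreducible component of $\mathcal H$ has dimension at least
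\begin{equation}\label{eq:dimH}
 \chi\bigl(\CP^1,f^*T^{1,0}M\otimes\mathcal O(-1)\bigr)=d.
\end{equation}
The group $\C^*$ acts on $\mathcal H$ by $f(\zeta)\mapsto f(t\zeta)$. This action preserves the evaluation map $\mathrm{ev}(f)=f(\infty)$.

The following lemma is an analytic form of the rigidity lemma in Mori's bend-and-break \cite{Mori}.

\begin{lemma}\label{lem:rigid}
If $f_k\in\mathcal H$ and $\mathrm{ev}(f_k)\to y\ne x$, then a subsequence converges in $\mathcal H$ after the action of $\C^*$. Every nonempty fibre $\mathrm{ev}^{-1}(y)$ with $y\ne x$ has dimension one.
\end{lemma}
\begin{proof}
By Gromov compactness, a subsequence converges to a stable map of degree $d$ with two marked points. Since $d$ is minimal, the limit has exactly one nonconstant component. By stability, a nonempty tree of constant components would contain both marked points. This is impossible, because they have distinct images $x$ and $y$. The first assertion follows.

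Let $\mathcal S$ be an irreducible component of $\mathrm{ev}^{-1}(y)$. It is closed and $\C^*$-invariant. Expand $f\in\mathcal S$ at $0$ and at $\infty$ in fixed holomorphic coordinates centred at $x$ and $y$. The Taylor coefficients are holomorphic functions on $\mathcal S$. A coefficient of $\zeta^k$ at $0$ has weight $k$, and a coefficient of $\zeta^{-\ell}$ at $\infty$ has weight $-\ell$.

Choose a coefficient $b\not\equiv0$ of weight $-\ell$, with $\ell\ge1$. For any coefficient $a$ of weight $k\ge1$, the function $a^\ell b^k$ is invariant. By the first assertion its modulus attains a maximum on $\mathcal S$, so it is constant. Thus each $a$ takes finitely many values on $\{b=1\}$. Since $f$ is determined by its Taylor series at $0$, the connected components of $\{b=1\}$ are points. This set meets every orbit in $\{b\ne0\}$, so $\dim\mathcal S=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Mori}]
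The first assertion is Proposition~\ref{prop:rational}. Assume that $d\ge n+1$, and put $Z=\mathrm{ev}(\mathcal H)\setminus\{x\}$. This set is nonempty. By Lemma~\ref{lem:rigid} it is closed in $M\setminus\{x\}$.

The set $Z$ is also open. Indeed, the components of $\mathcal H$ have dimension at least $n+1$ by \eqref{eq:dimH}, and the fibres of $\mathrm{ev}$ over $Z$ have dimension one. A general local hypersurface section through a point of such a fibre has dimension at least $n$ and maps finitely to $M$. Its image therefore contains a neighbourhood of the corresponding point of $Z$. Hence $Z=M\setminus\{x\}$, and every point of $M$ is joined to $x$ by a rational curve.

The $\alpha$-area of a one-cycle $Y$ equals $\int_Y\Omega$, and so it is constant on each component of the cycle space. By Bishop's theorem \cite{Bishop}, these components are compact. Thus $M$ is Moishezon by (F2). Since $\alpha$ is pluriclosed, (F3) shows that $M$ is K\"ahler, and hence projective. It is uniruled, so (F4) gives $M\cong\CP^n$.
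\end{proof}

\subsection{Proofs of the curvature statements}
\begin{proof}[Proof of Theorem~\ref{thm:Ric3}]
By Lemma~\ref{lem:tame}, the hypothesis of Theorem~\ref{thm:Mori} holds, so $M$ contains a rational curve. Under \eqref{eq:criterion}, the same lemma shows that every rational curve has degree greater than $n$. Theorem~\ref{thm:Mori} then gives $M\cong\CP^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
The assumption on $\delta$ is equivalent to $(n-1)(4\delta-3)>n-2$. In particular $\delta>3/4$. Lemma~\ref{lem:pinch} gives both $\Rea\Ric_h^{(3)}>0$ and \eqref{eq:criterion}. The conclusion follows from Theorem~\ref{thm:Ric3}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:34}]
The statements about rational curves follow from Lemmas~\ref{lem:tame} and \ref{lem:pinch} and Proposition~\ref{prop:rational}. Suppose that $M$ is in class $\mathcal C$. The form $\alpha=\Rea\Ric_h^{(3)}$ is a pluriclosed metric, so $M$ is K\"ahler by (F3). Choose a K\"ahler form $\omega_0\le\alpha$. For every K\"ahler form $\omega_1$ and every irreducible subvariety $Y$ of dimension $p\ge1$,
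\[
 \int_Y\bigl(2\pi c_1(M)-[\omega_0]\bigr)\wedge\omega_1^{p-1}
 =\int_Y(\alpha-\omega_0)\wedge\omega_1^{p-1}\ge0.
\]
By Demailly--P\u aun \cite{DP}, these inequalities imply that $2\pi c_1(M)-[\omega_0]$ is nef. Hence $c_1(M)$ is a K\"ahler class.
\end{proof}

\section{The optimal pinching constant}\label{sec:optimal}

By \eqref{eq:Bdef}, a complex space form of nonzero curvature satisfies the hypothesis of Theorem~\ref{thm:optimal} with $\delta=2/(n+1)$. It remains to prove the inequality and to identify the equality case. We use repeatedly that $s=nB_h(e,(1,\ldots,1))$.

\subsection{Positive curvature}
\begin{proof}[Proof of Theorem~\ref{thm:optimal}(1)]
We have $s\le nK$ and $H_h\ge\delta K$. Berger's formula and \eqref{eq:Gauduchon} give
\[
 n(n+1)\delta\int_MK\omega^n\le\int_M(s+\hat s)\,\omega^n
 =\int_M(2s-|\eta|^2)\,\omega^n\le2n\int_MK\omega^n.
\]
Thus $\delta\le2/(n+1)$. If equality holds, then $\eta=0$, $s=nK$, and $H_h=\delta K$ in every direction. In particular $K$ is smooth.

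In any unitary frame, the function $\sum R_{i\bar ij\bar j}a_ia_j-K\sum a_i^2$ is nonpositive for $a\ge0$ and vanishes at $a=(1,\ldots,1)$. Its gradient vanishes there, so
\[
 \Ric^{(1)}+\Ric^{(2)}=2K\omega.
\]
Polarizing $H_h=\delta K$ and taking a trace gives
\[
 \Ric^{(1)}+\Ric^{(2)}+\Ric^{(3)}+\Ric^{(4)}=2(n+1)\delta K\omega=4K\omega.
\]
Since $\eta=0$, \eqref{eq:Riceta} yields $\Ric^{(3)}=\Ric^{(4)}=\Ric^{(1)}$. Hence $K\omega=\Ric^{(1)}$ is closed. Wedge $d(K\omega)=0$ with $\omega^{n-2}$ and use $d\omega^{n-1}=0$. We obtain $dK\wedge\omega^{n-1}=0$, so $K$ is constant. Therefore $h$ is K\"ahler, with $H_h\equiv\delta K$.
\end{proof}

\subsection{Negative curvature}
We compare $h$ with a K\"ahler--Einstein metric, as Tang does in \cite{Tang}. Since $h$ need not be pluriclosed, the Bochner formula is used in integrated form. For related Bochner arguments with a Hermitian metric on a K\"ahler manifold, see Wan \cite{Wan} and Qin--Tian \cite{QT1}.

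\begin{proof}[Proof of Theorem~\ref{thm:optimal}(2)]
Put $\kappa=\delta K$. Then $H_h\le-\kappa$ and $s\ge-nK$. By the Ahlfors--Schwarz lemma and (F1), $K_M$ is ample. By \cite{Aubin,Yau}, there is a K\"ahler metric $g$ with $\Ric_g=-\omega_g$. Set $u=\tr_gh$ and $q=|h|_g^2$.

Let $D$ be the Chern connection of $g$. In $g$-normal coordinates,
\[
 R^h_{i\bar jk\bar\ell}=-D_{\bar j}D_ih_{k\bar\ell}
 +h^{p\bar r}D_ih_{k\bar r}\,D_{\bar j}h_{p\bar\ell}
 +\sum_pR^g_{i\bar jk\bar p}h_{p\bar\ell}.
\]
Contract with $v^i\bar v^jv^k\bar v^\ell$, and average over a standard complex Gaussian vector $v$ for $g$. The left-hand side is at most $-\kappa(u^2+q)$. On the right, the first term becomes a divergence, the second is nonnegative, and the third becomes $-2u$. Integrating and using $q\ge u^2/n$, we get
\begin{equation}\label{eq:integrated}
 \frac{(n+1)\kappa}n\int_Mu^2\omega_g^n\le\kappa\int_M(u^2+q)\,\omega_g^n\le2\int_Mu\,\omega_g^n.
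\end{equation}

Next let $\Psi=\log(\omega_g^n/\omega^n)$. Then
\[
 \tr_h(\ii\partial\bp\Psi)=s+\tr_hg\ge-nK+ne^{\Psi/n}.
\]
The maximum principle gives $e^{\Psi/n}\le K$. Hence $u\ge ne^{-\Psi/n}\ge n/K$ everywhere. Substituting this into \eqref{eq:integrated} yields $(n+1)\kappa\le2K$, that is, $\delta\le2/(n+1)$.

If equality holds, then $u\equiv n/K$ and $q=u^2/n$. Thus $h=g/K$ is K\"ahler. Equality in the Gaussian average gives $H_h\equiv-\kappa$.
\end{proof}

\begin{remark}\label{rem:scope}
We do not claim that the constant in Theorem~\ref{thm:sphere} is optimal. The proof uses the real bisectional curvature in Lemma~\ref{lem:pinch}, and it does not give a sphere theorem under pinching of $H_h$ alone. The hypothesis of class $\mathcal C$ in the last assertion of Corollary~\ref{cor:34} would be unnecessary given a positive answer to the question of Streets--Tian \cite{ST}, whether a compact complex manifold tamed by a symplectic form is K\"ahler. Finally, our results concern curvature of a definite sign. They do not decide whether $H_h\equiv0$ implies Chern flatness in dimensions four, five and six.
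\end{remark}

\end{document}
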